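# Bounded Holomorphic Division and Commutant Lifting on Bergman Quotient Modules

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\Omega$ be a smoothly bounded domain that is strictly pseudoconvex or convex of finite type, and let $A$ be a matrix of functions holomorphic near $\overline\Omega$. We prove that $AG=\phi$ has a bounded holomorphic solution if and only if it has uniformly bounded solutions on the Kobayashi balls of a fixed radius. Nothing is assumed about the singularities of $A$. More generally, we prove that sections of any coherent quotient of $\mathcal O^r$ lift with supremum norm estimates. This gives the corona theorem for bounded rational or meromorphic data, a Briançon–Skoda theorem in $H^\infty$ with the optimal exponent, and a commutant lifting theorem for the associated quotients of the Bergman module. The main step is a matrix correction of the kernel of an integral formula, which removes its logarithmic divergence.

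## 1 Introduction

Throughout, $\Omega\subset\mathbb C^n$ is a bounded domain with $C^\infty$ boundary that is either strictly pseudoconvex or convex of finite type. The basic example is the unit ball $\mathbb B_n$. The Bergman space $L^2_a(\Omega)^r$ is a Hilbert module over the algebra $\mathcal O(\overline\Omega)$ of functions holomorphic near $\overline\Omega$. A coherent subsheaf $\mathcal K\subset\mathcal O^r$, defined near $\overline\Omega$, determines a submodule and a quotient module
$$P=L^2_a(\Omega)^r\cap\mathcal K(\Omega),\qquad Q=P^\perp .$$
The same letters denote the orthogonal projections. A function $h$ acts on $Q$ by $S_h=QM_h|_Q$.

Douglas and Wang [DW] studied the case where $\mathcal K$ is the ideal of a variety that is smooth on $\partial\mathbb B_n$ and transversal to it. They connected the essential normality of $Q$ with holomorphic extension in the $L^2$ norm, and established both. The Arveson–Douglas conjecture, which motivated them, has recently been proved by Bruce and Dor-On [BD] and by Ding, Fang and Tang [DFT1, DFT2]. These are Hilbert space results. The maps between the modules are governed by the supremum norm, and lead to two classical questions.

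**Division Problem.** *Given a holomorphic matrix $A$, for which $\phi$ does $AG=\phi$ have a solution $G\in H^\infty(\Omega)^r$?*

**Lifting Problem.** *Is every bounded module map into $Q$ induced by a bounded holomorphic matrix?*

Both ask when a section of $\mathcal O^r/\mathcal K$ has a bounded representative. For $r=1$ this is the bounded extension problem. For the Division Problem one takes $\mathcal K=\ker A$.

Many partial answers are known. Henkin [He] and Amar [Am1] obtained bounded extensions from submanifolds of strictly pseudoconvex domains; Diederich and Mazzilli [DM] treated affine sections of convex domains of finite type; Alexandre and Mazzilli [AM1, AM2] obtained $L^p$ and BMO extensions from singular hypersurfaces; Andersson [An3] gave $L^p$ estimates for non-reduced subspaces with smooth transversal support. For division, Carleson [C] proved the corona theorem in the disc; Skoda [Sk] proved $L^2$ estimates in all dimensions; Varopoulos [V], Amar [Am2] and Andersson and Carlsson [AC] solved corona problems in several variables in BMO or in $H^p$, $p<\infty$; Alexandre and Mazzilli [AM3] treated two generators with common zeros in $\mathbb C^2$, with solutions in $L^p$ or BMO. In several variables these division theorems stop short of $H^\infty$. Commutant lifting holds on the Hardy space of the disc [Sa, SF] and on the Drury–Arveson space [BTV]. It fails for general quotients of the Bergman space (Example 6.3).

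In this paper we solve both problems for all data that continue across the boundary. Let $B_\Omega(a,\varrho)$ be the Kobayashi ball of radius $\varrho$ about $a$. For a section $\phi$ of $\mathcal O^r/\mathcal K$ over $\Omega$, put
$$\|\phi\|_\varrho=\sup_{a\in\Omega}\ \inf\Big\{\sup_{B_\Omega(a,\varrho)}|F| : F\text{ is holomorphic and represents }\phi\text{ on }B_\Omega(a,\varrho)\Big\}.$$
This is finite if $\phi$ has a bounded representative. In Sections 3 and 4 we prove the converse.

**Theorem 1.1** (Theorem 4.1). *For every $\varrho>0$ there is a linear operator $E$, defined on the sections with $\|\phi\|_\varrho<\infty$, such that $E\phi\in H^\infty(\Omega)^r$ represents $\phi$ and $\|E\phi\|_\infty\le C\|\phi\|_\varrho$.*

Section 5 applies this to division.

**Theorem 1.2** (Theorem 5.1). *Let $A$ be a matrix holomorphic on $\Omega$ and meromorphic near $\overline\Omega$. Then $AG=\phi$ has a bounded holomorphic solution on $\Omega$ if and only if it has uniformly bounded holomorphic solutions on the balls $B_\Omega(a,\varrho)$.*

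**Corollary 1.3** (Corollary 5.2). *The corona theorem, and its matrix version, hold for bounded holomorphic data that are meromorphic near $\overline\Omega$. In particular they hold for bounded rational functions on $\mathbb B_n$.*

**Corollary 1.4** (Corollary 5.4). *If $f_1,\dots,f_r\in\mathcal O(\overline\Omega)$, $\phi\in\mathcal O(\Omega)$ and $|\phi|\le|f|^{\min(n,r)}$, then $\phi\in f_1H^\infty+\dots+f_rH^\infty$. The exponent is optimal.*

Section 6 returns to Hilbert modules.

**Theorem 1.5** (Theorem 6.1). *Every bounded module map $X$ from a quotient module of $L^2_a(\Omega)^q$ into $Q$ is the compression of a bounded holomorphic matrix $\Theta$, with $\|\Theta\|_\infty\le C\|X\|$.*

The proof starts from an integral formula in the style of Berndtsson [B] and Andersson [An1, An2]. To estimate its kernel we need compactness of the rescaled sheaves. For polynomial modules, compactness of this kind and the resulting uniform division are central in [BD, DFT1, DFT2]. Here we obtain them from the local flattening theorem. The formula then gives a representative to which each dyadic scale contributes a bounded amount, so it may grow logarithmically.

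The new step is Lemma 4.2. We multiply each piece of the kernel by a holomorphic matrix that is the identity modulo $\mathcal K$. Seen from any one point, these matrices agree, up to summable errors, with a projection that changes at most $r$ times. Stokes' theorem then bounds the whole sum. The idea of damping a kernel to reach $L^\infty$ goes back to Jones [J], who used a scalar exponential factor in one variable.

## 2 Preliminaries

Until the last step of Section 4, $\Omega$ is convex of finite type and $0\in\Omega$. Constants in $\lesssim$ depend only on $\Omega$, $\mathcal K$ and $\varrho$. The letter $\mu$ denotes an exponent with the same dependence, which may increase from line to line. A large integer $N$ is chosen last. Constants may depend on $N$, but $\mu$ does not. We use Cartan's Theorem B freely, and also the fact that sections of a coherent subsheaf are closed under locally uniform limits.

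Let $p$ be the Minkowski functional of $\Omega$ and let $\delta=1-p$. For $z\in\mathbb C^n$ and $t>0$, let $\|\cdot\|_{z,t}$ be the norm with unit ball
$$\{u: p(z+\lambda u)<p(z)+t\text{ for all }|\lambda|\le1\}.$$
For $a\in\Omega$ put
$$\|u\|_a=\|u\|_{a,\delta(a)},\qquad R(a,z)=1+\|z-a\|_a .$$
The next two lemmas are standard; compare [M, Fra].

**Lemma 2.1.**

1. *If $s\le t$, then $\|u\|_{z,t}\le\|u\|_{z,s}\le(t/s)\|u\|_{z,t}$.*
2. *$p(z+u)\ge p(z)-t\|u\|_{z,t}$. If $\|u\|_{z,t}\le1$, then also $p(z+u)\le p(z)+t\|u\|_{z,t}$.*
3. *If $\|x-z\|_{z,t}\le1/8$, then $\frac23\|u\|_{z,t}\le\|u\|_{x,t}\le\frac43\|u\|_{z,t}$.*
4. *There is $\gamma\in(0,1]$ such that $\|u\|_{z,t}\lesssim(s/t)^\gamma\|u\|_{z,s}$ for $z\in\Omega$ and $\delta(z)\le s\le t$.*
5. *For $a,z\in\Omega$ and $R=R(a,z)$, we have $\delta(z)\le R\delta(a)$ and $R^{-\mu}\|u\|_a\lesssim\|u\|_{z,\delta(a)}\lesssim R^\mu\|u\|_a$.*

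*Proof.* Parts (1) and (2) follow from convexity along lines through $z$. If $\|x-z\|_{z,t}\le\epsilon<1/2$ and $\|u\|_{z,t}<1-2\epsilon$, then (2) gives $p(x+u)-p(x)<t$. So $\|u\|_{x,t}\le(1-2\epsilon)^{-1}\|u\|_{z,t}$. Use this with $\epsilon=1/8$, and then with $x,z$ exchanged and $\epsilon=1/6$, to get (3).

For (4), let $|u|=1$, let $z$ be near $\partial\Omega$, and put
$$\Phi(\sigma)=\max_{|\lambda|\le\sigma}|p(z+\lambda u)-p(z)|.$$
By convexity the absolute value can be dropped, so $\Phi(1/\|u\|_{z,t})=t$. Let $\tau$ be the type, and let $c_k$ be the size of the Taylor coefficients of order $k$ of $\lambda\mapsto p(z+\lambda u)$. Then $c_1+\dots+c_\tau\gtrsim1$, so $\Phi(\sigma)\approx\sum_{k=1}^\tau c_k\sigma^k$ for small $\sigma$. Hence $\Phi(\theta\sigma)\gtrsim\theta^\tau\Phi(\sigma)$ for $\theta\le1$. This is (4), with $\gamma=1/\tau$, for $t$ below some $t_0$. For $t\ge t_0$ we have $\|u\|_{z,t}\approx|u|/t$, and (4) follows in general.

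The first assertion of (5) is (2). For the second, take $t=CR^{1/\gamma}\delta(a)$. By (4), $\|z-a\|_{a,t}\le1/8$. Now apply (3) and (1). ∎

**Lemma 2.2.** *For $a\in\Omega$ there are complex linear forms $\ell_1,\dots,\ell_n$ such that $\operatorname{Re}\ell_i(z-a)<1$ on $\Omega$ and*
$$\max_i|\ell_i(u)|\le\|u\|_a\le\sum_i|\ell_i(u)|.$$

*Proof.* The forms with $\operatorname{Re}\ell(z-a)<1$ on $\Omega$ make up a compact set. By the Hahn–Banach theorem, $\|u\|_a$ is the maximum of $|\ell(u)|$ over this set. Choose $n$ members whose determinant has the largest modulus. By Cramer's rule, every other member is a combination of them with coefficients of modulus at most one. ∎

Let $\Lambda_a$ be the inverse of the map $(\ell_1,\dots,\ell_n)$, and put
$$T_a\xi=a+\Lambda_a\xi,\qquad |u|_a=|\Lambda_a^{-1}u|,\qquad D(a,s)=\{z:|z-a|_a<s\}.$$
The matrices $\Lambda_a$ are uniformly bounded. Linear discs through $a$ show that $D(a,s)\subset B_\Omega(a,\varrho)$ when $\sqrt n\,s\le\tanh\varrho$.

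By Lemma 2.1 there is $C_0\ge4$ with the following properties for $s\le1/C_0$. For $z\in D(a,2s)$ we have $|\delta(z)-\delta(a)|\le\delta(a)/8$ and $|\cdot|_z\approx|\cdot|_a$. If $D(a,s)$ meets $D(b,s)$, then $D(a,2s)\subset D(b,C_0s)$.

Fix a small $s_0\le1/C_0$ and let $s_k=s_0C_0^{-k}$. Choose a maximal family of disjoint ellipsoids $D(a_j,s_{n+2})$. The ellipsoids $D(a_j,s_{n+1})$ cover $\Omega$, and their doubles have bounded overlap. Take a smooth partition of unity $\chi_j$ with $\operatorname{supp}\chi_j\subset D(a_j,2s_{n+1})$.

We measure a differential form on $\operatorname{supp}\chi_j$ by the size of its coefficients in the coordinate $\eta=T_{a_j}^{-1}w$, and integrate such sizes with respect to Lebesgue measure in $\eta$. We may assume $|d\chi_j|\lesssim1$.

Define integers $k(j)$ and, for $z\in\Omega$, $k_z$ by
$$2^{-k(j)-1}<\delta(a_j)\le2^{-k(j)},\qquad 2^{-k_z-1}<\delta(z)\le2^{-k_z}.$$
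Write $R_j=R(a_j,z)$. If the supports of $\chi_i$ and $\chi_j$ meet, then $|k(i)-k(j)|\le1$ and $R_i\approx R_j$.

**Lemma 2.3.** *For a suitable $\mu$, all $z\in\Omega$ and all $k$,*
$$\sum_{k(j)=k}R_j^{-\mu}\lesssim1,\qquad R_j\ge2^{k(j)-k_z-1}.$$

*Proof.* Consider the $j$ with $k(j)=k$ and $R_j\le R$. By Lemma 2.1(5), in the norm $\|\cdot\|_{z,2^{-k}}$ the disjoint sets $D(a_j,s_{n+2})$ contain balls of radius $\gtrsim R^{-\mu}$ and lie in one ball of radius $\lesssim R^\mu$. So their number is bounded by a constant times a fixed power of $R$. This gives the first inequality. The second is $\delta(z)\le R_j\delta(a_j)$. ∎

We use the notation of [An1] for integral formulas. Let $\iota_z$ be contraction with $2\pi i\sum(w_k-z_k)\partial/\partial w_k$, and let $\nabla_z=\iota_z-\bar\partial_w$. This is an antiderivation with square zero. For a Hermitian norm $|\cdot|$, put
$$b=\frac{\partial|w-z|^2}{2\pi i|w-z|^2},\qquad \beta=\sum_{k=1}^n b\wedge(\bar\partial b)^{k-1}.$$
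Then $\nabla_z\beta=1-[z]$ as currents. So every smooth compactly supported sum $\omega$ of $(k,k)$-forms satisfies
$$\int\omega_{n,n}=\omega_{0,0}(z)+\int(\beta\wedge\nabla_z\omega)_{n,n}.\tag{2.1}$$

**Lemma 2.4.** *Fix $z\in\Omega$, and form $\beta$ with the norm $|\cdot|_z$. Then $\int_{\operatorname{supp}\chi_j}|\beta|\lesssim R_j^\mu$. Formula (2.1) remains valid, for this norm and for the Euclidean norm, if $\omega$ is smooth on $\Omega$ and $|\omega|+|\nabla_z\omega|=O(R_j^{-N})$ on $\operatorname{supp}\chi_j$, with $N$ large.*

*Proof.* Let $w\in\operatorname{supp}\chi_j$. By Lemma 2.1(1),(5),
$$\|u\|_z\le\max\{1,\delta(a_j)/\delta(z)\}\,\|u\|_{z,\delta(a_j)}\lesssim(1+\|w-z\|_z)R_j^\mu\|u\|_{a_j}.$$
The component of $\beta$ of degree $2k-1$ is homogeneous of degree $1-2k$ in $w-z$. Hence
$$|\beta|\lesssim R_j^\mu(1+\|w-z\|_z^{-1})^{2n-1}.$$
If $\|w-z\|_z$ is small somewhere on the support, the norms at $z$ and $a_j$ are comparable and the singularity is integrable. This proves the estimate. For the Euclidean norm, $|\beta|$ is bounded away from $z$.

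Now apply (2.1) to $\omega\sum_{k(j)\le L}\chi_j$. By Lemma 2.3 all integrals converge, and the term containing the derivative of the cutoff tends to zero as $L\to\infty$. ∎

For a compact product $K$ of convex plane sets, let $\mathcal A(K)$ be the Banach space of functions continuous on $K$ and holomorphic inside.

**Lemma 2.5.** *Let $d_1,d_2$ be holomorphic matrices with $\ker d_1=\operatorname{im}d_2$ near a point. The point has arbitrarily small neighborhoods $K$ with the following property. Suppose $d_1',d_2'$ are holomorphic near $K$, sufficiently close to $d_1,d_2$ on $K$, and $d_1'd_2'=0$. Then there is a linear operator $\Gamma$ between spaces of $\mathcal A(K)$-valued vectors, of uniformly bounded norm, such that $d_1'\Gamma h=h$ for every section $h$ of $\operatorname{im}d_1'$ near $K$.*

*Proof.* Extend $d_1,d_2$ to a finite free resolution. By Douady's theorem on privileged neighborhoods [Do, §7], there are arbitrarily small $K$ over which the corresponding complex of Banach spaces is split exact in positive degrees. Thus $d_2h_1+h_0d_1=I$ for bounded operators $h_0,h_1$.

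The operator $T=d_2'h_1+h_0d_1'$ is close to $I$ and preserves $\ker d_1'$, so $T^{-1}$ also preserves it. Therefore $d_1'=d_1'T^{-1}T=d_1'T^{-1}h_0d_1'$. Take $\Gamma=T^{-1}h_0$ and use Theorem B on $K$. ∎

The last tool is the local flattening theorem [HLT, Théorème 4], [Hi, Theorem 4.4]. It is stated there for complex spaces. The form below follows by applying it to the space with structure sheaf $\mathcal O\oplus\mathcal M$, where $\mathcal M^2=0$.

**Lemma 2.6.** *Let $S,Y$ be complex manifolds, $\mathcal M$ a coherent sheaf on $S\times Y$, $o\in S$, and $L\subset Y$ compact. There are finitely many maps $\sigma_\alpha:S_\alpha\to S$, each a finite composition of local blowings-up, and compact sets $K_\alpha\subset S_\alpha$ whose images cover a neighborhood of $o$, such that the strict transform $\mathcal M_\alpha$ on $S_\alpha\times Y$ is flat over $S_\alpha$ along $(K_\alpha\cap\sigma_\alpha^{-1}(o))\times L$.*

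At each blowing-up, the strict transform is the pullback divided by the sections annihilated by a power of the exceptional ideal. So it equals the pullback over any open set where $\mathcal M$ is already flat.

## 3 Hefer Forms with Uniform Estimates

Let $\mathcal K$ be defined on a convex neighborhood $W$ of $\overline\Omega$. Let $\|\phi\|$ be the supremum over $j$ of the least supremum norm of a representative of $\phi$ on $D(a_j,s_0)$. The purpose of this section is the following result.

**Theorem 3.1.** *There are an integer $m\ge1$, a neighborhood $U=(1+c)\Omega$ of $\overline\Omega$, and linear maps $\phi\mapsto\Psi_j$ with the following properties. Each $\Psi_j(w,y)$ is a $\mathbb C^r$-valued sum of $(k,k)$-forms, smooth in $w$, supported in $w\in\operatorname{supp}\chi_j$, and holomorphic in $y\in U$. With $\Psi=\sum_j\Psi_j$:*

1. *$(\Psi_j)_{0,0}=\chi_j(w)F_j(w)$, where $F_j$ represents $\phi$ on $D(a_j,s_0)$.*
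2. *For each $w$, the coefficients of $\nabla_y\Psi(w,y)$ are, as functions of $y$, sections of $\mathcal K$ over $U$.*
3. *$|\Psi_j|+|\nabla_y\Psi_j|\lesssim\|\phi\|\,R(a_j,y)^m$.*

We need two lemmas. Let $Y=W\times\mathbb P^n$, with coordinates $(y,[\xi_0:\xi])$, and identify $\mathbb C^n$ with $\{\xi_0=1\}$. The map $y\mapsto(y,T_a^{-1}y)$ is a closed embedding of $W$ in $Y$. Let $\mathcal J_a\subset\mathcal O_Y^r$ consist of the germs whose pullback belongs to $\mathcal K$. Fix a dilate $W_0$ of $\Omega$ with $\Omega\Subset W_0\Subset W$.

**Lemma 3.2.** *There are finitely many families of complexes on $W_0\times\mathbb P^n$,*
$$L_{6n+2}\xrightarrow{d^t_{6n+2}}\cdots\xrightarrow{d_2^t}L_1\xrightarrow{d_1^t}L_0=\mathcal O^r,\qquad L_k=\mathcal O(-m_k)^{r_k},\quad m_k\ge0,$$
*each depending continuously on a parameter $t$ in a compact metric space, and exact at $L_1,\dots,L_{6n+1}$ for every $t$. Every $\mathcal J_a$ is the image of one of the maps $d_1^t$.*

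*Proof.* Let $S$ be the space of pairs $(a,\Lambda)$, where $a\in\mathbb C^n$ and $\Lambda$ is an $n\times n$ matrix. On $S\times Y$, let $\mathcal M$ be the quotient of $\mathcal O^r$ by $\mathcal K$ (in the variable $y$) and by the ideal generated by the components of $\xi_0(y-a)-\Lambda\xi$.

Where $\Lambda$ is invertible, these equations define a graph over the variables $(a,\Lambda,y)$. So $\mathcal M$ is flat over $S$ there. Its fibre at $(a,\Lambda_a)$ is $\mathcal O_Y^r/\mathcal J_a$.

Let $o$ belong to the compact closure of $\{(a,\Lambda_a)\}$. Apply Lemma 2.6 with $L=\overline W_0\times\mathbb P^n$, and take $t_0\in K_\alpha\cap\sigma_\alpha^{-1}(o)$. The flat locus is open [Fri], so $\mathcal M_\alpha$ is flat near $\{t_0\}\times L$.

By the Grauert–Remmert theorem [BS, Chapter IV], a coherent sheaf near the product of a Stein compact set with $\mathbb P^n$ is, near that product, a quotient of a finite sum of copies of $\mathcal O(-i)$ for all large $i$. Start with $\mathcal O^r\to\mathcal M_\alpha$ and apply this to the successive kernels. We obtain a partial resolution of the required form near $\{t_0\}\times L$.

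By flatness, the resolution remains exact on the fibre over each $t$ in a compact neighborhood of $t_0$. If $\sigma_\alpha(t)=(a,\Lambda_a)$, the fibre of $\mathcal M_\alpha$ is $\mathcal O^r_Y/\mathcal J_a$. By compactness of the $K_\alpha$, the images of finitely many such neighborhoods cover a neighborhood of $o$. Finitely many points $o$ suffice. ∎

Let $m_0$ be $n$ plus the largest of the numbers $m_k$. For $s\le s_0$ and a convex open set $V$ with $\Omega\subset V\subset W_0$, let $\mathcal P^k(a,s,V)$ be the space of $\mathbb C^r$-valued $(k,0)$-forms $c(w,y,x)$ in $w$ that are holomorphic in $(w,y)\in D(a,s)\times V$ and polynomial of degree at most $m_0$ in $x\in\mathbb C^n$. To define the norm, substitute $w=T_a\eta$ and $x=T_a\xi$, expand in $\xi$ and $d\eta$, and take the $L^2$ norm of the coefficients in $(\eta,y)$. We include only forms of finite norm.

Write $c\equiv0$ if, for each $w$, the coefficients of $y\mapsto c(w,y,y)$ are sections of $\mathcal K$. For $k\ge1$, call $c$ a *cycle* if $\iota_xc\equiv0$. For $k=0$, call $c$ a cycle if $w\mapsto c(w,w,w)$ is a section of $\mathcal K$.

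**Lemma 3.3.** *Let $0\le k<n$, $s'<s$ and $\Omega\subset V'\Subset V$. There is $C$, independent of $a$, such that for every cycle $c\in\mathcal P^k(a,s,V)$ there is $b\in\mathcal P^{k+1}(a,s',V')$ with*
$$\iota_xb\equiv c,\qquad\|b\|\le C\|c\|.$$
*The form $b$ can be chosen to depend linearly on $c$.*

*Proof.* The solutions form a closed affine subspace of a Hilbert space, so the solution of least norm is linear in $c$. It remains to prove the estimate.

If it fails, there are points $a^\nu$ and cycles $c_\nu$ of norm one having no solution of norm at most $\nu$. Pass to a subsequence for which the complexes $d^\nu$ of Lemma 3.2 lie in one family and converge. We work on
$$Z=\{|\eta|<s\}\times V\times\mathbb P^n .$$
Let $\mathcal B(i)$ be the sheaf of locally uniformly bounded sequences of holomorphic sections of $\mathcal O(i)$. Let $\mathcal N(i)\subset\mathcal B(i)^r$ consist of the sequences with $h_\nu(\eta,\cdot)\in\mathcal J_{a^\nu}(i)$ for all $\eta$ and $\nu$.

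*The sheaves $\mathcal B(i)$, $i\ge0$, have no higher cohomology.* The Dolbeault complex of $\mathcal O(i)$ is exact in positive degrees, both on small polydiscs and on $Z$. Bounded sets of smooth forms are relatively compact, and compact sets lift through surjections of Fréchet spaces. So bounded sequences of smooth forms give a fine resolution of $\mathcal B(i)$ whose global sections are exact in positive degrees.

*The sheaves $\mathcal N(i)$, $i\ge m_0-n$, have no higher cohomology.* The maps $(d^\nu)$ give a sequence
$$\mathcal B(i-m_{6n})^{r_{6n}}\to\cdots\to\mathcal B(i-m_1)^{r_1}\to\mathcal N(i)\to0 .$$
It is exact. Indeed, Lemma 2.5, applied to the limit complex, solves the equations for all large $\nu$ with a common bound on a common neighborhood. The finitely many remaining $\nu$ are treated one at a time. The solution operators are linear, so they preserve holomorphic dependence on $\eta$. Dimension shifting now proves the assertion, since $Z$ has real dimension $6n$.

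Consequently, for $i\ge m_0-n$, the quotient $\mathcal Q(i)=\mathcal B(i)^r/\mathcal N(i)$ has no higher cohomology, and its global sections lift to $\mathcal B(i)^r$.

Let $\mathcal C_l$ be the sheaf of $(l,0)$-forms in $\eta$ with coefficients in $\mathcal Q(m_0+k-l)$. Contraction $\iota$ with $2\pi i(\xi_0\eta-\xi)$ makes these sheaves a complex. After homogenization, $(c_\nu)$ is a section of $\mathcal C_k$.

*The complex is exact in degrees $l\ge1$, and $(c_\nu)$ is locally a boundary.* Near a point where $\xi_0\eta\ne\xi$, one component of this vector is invertible, and it gives a contracting homotopy. Near a point where $\xi_0=1$ and $\eta=\xi$, put $\varphi_\theta(\eta)=\xi+\theta(\eta-\xi)$ and
$$Hc=\frac1{2\pi i}\int_0^1\varphi_\theta^*(\partial_\eta c)\,\frac{d\theta}\theta .$$
Cartan's formula gives $\iota H+H\iota=I-\varphi_0^*$. Both homotopies preserve bounded sequences. They are linear over functions of $(y,\xi)$, so they preserve $\mathcal N$. Finally, $\varphi_0^*$ vanishes in positive degrees, and in degree zero it sends a cycle into $\mathcal N$.

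Let $\mathcal Z_l$ be the image of $\mathcal C_{l+1}$ in $\mathcal C_l$. We have $\mathcal Z_n=0$ and exact sequences
$$0\to\mathcal Z_{l+1}\to\mathcal C_{l+1}\to\mathcal Z_l\to0 .$$
By descending induction, the $\mathcal Z_l$ with $l\ge k$ have no higher cohomology. Hence $(c_\nu)$ is the boundary of a global section of $\mathcal C_{k+1}$. This section lifts to a locally uniformly bounded sequence $(b_\nu)$ with coefficients in $\mathcal O(m_0-1)^r$.

The $b_\nu$ are polynomials in $\xi$, and their coefficients are uniformly bounded on $\{|\eta|<s'\}\times V'$. This contradicts the choice of $c_\nu$. ∎

*Proof of Theorem 3.1.* Choose dilates $W_0\Supset W_1\Supset\dots\Supset W_n\Supset U\Supset\Omega$. Let $F_j$ be the representative of $\phi$ of least $L^2$ norm on $D(a_j,s_0)$. It is linear in $\phi$.

Consider the tuples $J=(j_0,\dots,j_k)$, $k\le n$, for which the supports of the $\chi_{j_i}$ have a common point. We construct $c_J\in\mathcal P^k(a_{j_0},s_k,W_k)$ such that $\|c_J\|\lesssim\|\phi\|$, $c_{(j)}=F_j(w)$, and, for $k\ge1$,
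$$\iota_xc_J\equiv\sum_{i=0}^k(-1)^ic_{(j_0,\dots,\widehat{j_i},\dots,j_k)}.\tag{3.1}$$
Suppose the shorter tuples have been treated. The right side is defined on $D(a_{j_0},2s_k)\times W_{k-1}$. Its norm is $\lesssim\|\phi\|$, because the affine maps $T_{a_{j_i}}^{-1}T_{a_{j_0}}$ and their inverses are uniformly bounded. For $k=1$ it is a cycle because $F_{j_1}-F_{j_0}\in\mathcal K$. For $k\ge2$ it is a cycle because the Čech differential has square zero. Lemma 3.3 supplies $c_J$.

Now define
$$\Psi_j(w,y)=\sum_{k=0}^n(-1)^{k(k+1)/2}\sum_{J=(j,j_1,\dots,j_k)}\chi_j\,\bar\partial\chi_{j_1}\wedge\dots\wedge\bar\partial\chi_{j_k}\wedge c_J(w,y,y).$$
Property (1) is clear. Property (3), with $m=m_0+1$, follows from Cauchy's estimates.

For (2), apply $\iota_y$ to the part of $\Psi$ of bidegree $(k,k)$ and use (3.1). Since $\sum_j\bar\partial\chi_j=0$, only the term $i=0$ survives. Since $\sum_j\chi_j=1$, that term is $\bar\partial$ of the part of bidegree $(k-1,k-1)$. The part of bidegree $(n,n)$ is $\bar\partial$-closed for degree reasons. ∎

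## 4 Bounded Representatives

**Theorem 4.1.** *Let $\Omega$ be smoothly bounded, and either strictly pseudoconvex or convex of finite type. Let $\mathcal K\subset\mathcal O^r$ be coherent near $\overline\Omega$, and let $\varrho>0$. There is a linear operator $E$ that assigns to each section $\phi$ of $\mathcal O^r/\mathcal K$ over $\Omega$ with $\|\phi\|_\varrho<\infty$ a representative $E\phi\in H^\infty(\Omega)^r$, such that*
$$\|E\phi\|_\infty\le C\|\phi\|_\varrho .$$

We keep $m$ and $U$ from Theorem 3.1. Let $\mathcal K^\infty$ be the space of bounded sections of $\mathcal K$ over $U$, and put
$$[h]_j=\sup_{y\in U}|h(y)|\,R(a_j,y)^{-m}.$$
The following lemma is the heart of the proof. Its matrices do not depend on $z$, but its projections do.

**Lemma 4.2.** *There are $r\times r$ matrices $\Pi_j$, holomorphic on $U$, such that the columns of $I-\Pi_j$ are sections of $\mathcal K$ and the following holds. For each $z\in\Omega$ there are orthogonal projections $\pi_k$ on $\mathbb C^r$ and numbers $\epsilon_k>0$, $k\ge0$, with $\sum_k\epsilon_k\lesssim1$ and:*

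1. *$\|\pi_k-\pi_{k'}\|\le\epsilon_k$ when $|k-k'|=1$.*
2. *$|\pi_{k(j)}\kappa(z)|\lesssim\epsilon_{k(j)}R_j^\mu[\kappa]_j$ for all $\kappa\in\mathcal K^\infty$.*
3. *$\|\Pi_j(z)-\pi_{k(j)}\|\lesssim\epsilon_{k(j)}R_j^\mu$.*

*Proof.* **The matrices.** Define a seminorm on $\mathbb C^r$ by
$$N_j(v)=\inf\{[v-\kappa]_j:\kappa\in\mathcal K^\infty\}\le|v|.$$
Choose an orthonormal basis $e_1,\dots,e_r$ so that $e_i$ minimizes $N_j$ among the unit vectors orthogonal to $e_1,\dots,e_{i-1}$. By Montel's theorem there are $\kappa_i\in\mathcal K^\infty$ with $[e_i-\kappa_i]_j=N_j(e_i)$. In particular $[\kappa_i]_j\le2$. Put
$$\Pi_j=(I-\kappa_1e_1^*)(I-\kappa_2e_2^*)\cdots(I-\kappa_re_r^*).$$
The order of the factors matters. We have
$$I-\Pi_j=\sum_i\kappa_ie_i^*\prod_{i'>i}(I-\kappa_{i'}e_{i'}^*),\tag{4.1}$$
so the columns of $I-\Pi_j$ lie in $\mathcal K$. Every partial product has norm $\lesssim R_j^{rm}$ at $z$.

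**The projections.** Fix $z$. For $0\le k\le k_z$, put
$$[h]_{z,k}=\sup_{y\in U}|h(y)|\,(1+\|y-z\|_{z,2^{-k}})^{-m}.$$
These norms decrease as $k$ increases. By Lemma 2.1(5),
$$R_j^{-\mu}[h]_j\lesssim[h]_{z,k}\lesssim R_j^\mu[h]_j\qquad(k=k(j)).\tag{4.2}$$
By Lemma 2.1(2), $U$ contains the ball $\|y-z\|_{z,2^{-k}}<c$. Use the Schwarz lemma inside this ball and the definition of $[h]_{z,k}$ outside it. For holomorphic $h$ we get
$$|h(y)-h(z)|\lesssim[h]_{z,k}\,\|y-z\|_{z,2^{-k}}(1+\|y-z\|_{z,2^{-k}})^{m-1}.$$
Lemma 2.1(1),(4) then give
$$[h-h(z)]_{z,k'}\lesssim2^{-\gamma(k'-k)}[h]_{z,k}\qquad(k\le k'\le k_z).\tag{4.3}$$

On the space $X=\{\kappa(z):\kappa\in\mathcal K^\infty\}$, define the seminorms
$$\alpha_k(x)=\inf\{[\kappa-x]_{z,k}:\kappa\in\mathcal K^\infty,\ \kappa(z)=x\}.$$
They decrease in $k$. By (4.3), for $k\le k'$,
$$\alpha_{k'}\lesssim2^{-\gamma(k'-k)}\alpha_k,\qquad\alpha_{k'}(\kappa(z))\lesssim2^{-\gamma(k'-k)}[\kappa]_{z,k}.\tag{4.4}$$

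Let $l(k)$ be the largest dimension of a subspace of $X$ on which $\alpha_k(x)\le|x|$. This function is nondecreasing. So $\{0,\dots,k_z\}$ splits into at most $r+1$ intervals on which it is constant.

Let $[k_0,k_1]$ be one of them, with value $l$. Choose an $l$-dimensional subspace $V\subset X$ on which $\alpha_{k_0}(x)\le|x|$, and let $\pi$ be the orthogonal projection of $\mathbb C^r$ onto $V^\perp$. For $k_0\le k\le k_1$, set
$$\pi_k=\pi,\qquad\epsilon_k=2^{-\gamma(k-k_0)}+2^{-\gamma(k_1-k)}.$$
For $k>k_z$, set $\pi_k=\pi_{k_z}$ and $\epsilon_k=2^{k_z-k}$.

Then $\sum\epsilon_k\lesssim1$. Property (1) holds because $\epsilon_k\ge1$ at the endpoints of the intervals. If $k=k(j)>k_z$, then $\epsilon_kR_j\ge1/2$ by Lemma 2.3, and (2) and (3) are immediate. From now on let $k=k(j)\in[k_0,k_1]$.

**Proof of (2).** By (4.4), $\alpha_{k_1}(v)\le\theta|v|$ on $V$, where $\theta=C2^{-\gamma(k_1-k_0)}$. We claim that
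$$|\pi x|\le2\alpha_{k_1}(x)+2\theta|x|\qquad(x\in X).\tag{4.5}$$
We may assume $\theta\le1/2$ and $\pi x\ne0$. The space $V+\mathbb C\pi x\subset X$ has dimension $l+1$, so it contains a unit vector on which $\alpha_{k_1}>1$. Splitting this vector into its two orthogonal components gives
$$1<\tfrac12+\alpha_{k_1}(\pi x)/|\pi x|.$$
Also $\alpha_{k_1}(\pi x)\le\alpha_{k_1}(x)+\theta|x|$, since $x-\pi x\in V$. This proves (4.5).

Take $x=\kappa(z)$ and use (4.4). We get $|\pi\kappa(z)|\lesssim2^{-\gamma(k_1-k)}[\kappa]_{z,k}$. With (4.2), this is (2).

**Proof of (3).** By (4.4) and (4.2),
$$N_j(v)\lesssim\epsilon_kR_j^\mu|v|\qquad(v\in V).$$
For $i\le l$, the space $V$ contains a unit vector orthogonal to $e_1,\dots,e_{i-1}$. The choice of $e_i$ therefore gives $N_j(e_i)\lesssim\epsilon_kR_j^\mu$. Evaluating at $z$, and using (2), we obtain
$$|\kappa_i(z)-e_i|\lesssim\epsilon_kR_j^\mu\quad(i\le l),\qquad|\pi\kappa_i(z)|\lesssim\epsilon_kR_j^\mu\quad(i\le r).\tag{4.6}$$
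In particular $|\pi e_i|\lesssim\epsilon_kR_j^\mu$ for $i\le l$. The orthogonal projection $\pi'=\prod_{i\le l}(I-e_ie_i^*)$ has the same rank as $\pi$. Hence
$$\|\pi-\pi'\|=\|\pi(I-\pi')\|\lesssim\epsilon_kR_j^\mu .$$
By the first estimate in (4.6), the product of the first $l$ factors of $\Pi_j(z)$ is $\pi'+O(\epsilon_kR_j^\mu)$. Therefore
$$\Pi_j(z)=\pi\prod_{i>l}(I-\kappa_i(z)e_i^*)+O(\epsilon_kR_j^\mu).$$
Expand the remaining product as in (4.1). By the second estimate in (4.6), the right side is $\pi+O(\epsilon_kR_j^\mu)$. ∎

*Proof of Theorem 4.1.* In Steps 1–3 the domain is convex. We choose $s_0$ so small that $\|\phi\|\le\|\phi\|_\varrho$, and assume $\|\phi\|\le1$.

**Step 1. The operator.** For $a\in\Omega$, put $\lambda_i(z)=2-\ell_i(z-a)$, with the forms of Lemma 2.2. On $\Omega$ we have $|\lambda_i(z)|\ge(1+|\ell_i(z-a)|)/4$. Define
$$H_a(w,z)=-\frac1{2\pi i}\sum_{k=1}^n\Big(\prod_{i<k}\frac{\lambda_i(w)}{\lambda_i(z)}\Big)\frac{d\ell_k(w)}{\lambda_k(z)}.$$
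For $w\in D(a,s_0)$ and $z\in\Omega$, this form has bounded coefficients in the coordinate $T_a^{-1}w$, and
$$1+\iota_zH_a=\prod_i\frac{\lambda_i(w)}{\lambda_i(z)}=O(R(a,z)^{-1}).$$
Put
$$g=\Big(1+\nabla_z\sum_j\chi_jH_{a_j}\Big)^{N+n}.$$
Then $g$ is holomorphic in $z\in\Omega$, $\nabla_zg=0$, and $g_{0,0}(z,z)=1$. The expression in parentheses is a scalar of size $O(R_j^{-1})$ plus a bounded $(1,1)$-form. Hence $|g|\lesssim R_j^{-N}$ on $\operatorname{supp}\chi_j$.

With $\Psi_j$ from Theorem 3.1, define
$$E_j(z)=\int\big(g(w,z)\wedge\Psi_j(w,z)\big)_{n,n},\qquad E\phi=\sum_j\Pi_jE_j .$$
Both $E_j$ and $\Pi_jE_j$ are $O(R_j^{\mu-N})$. By Lemma 2.3, both series converge locally uniformly on $\Omega$ when $N$ is large. The map $E$ is linear.

**Step 2. $E\phi$ represents $\phi$.** Since $\Pi_jE_j-E_j\in\mathcal K(\Omega)$, it suffices to consider $F=\sum E_j$. Lemma 2.4, with the Euclidean norm, gives
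$$F(z)=\sum_j\chi_j(z)F_j(z)+\int(\beta\wedge g\wedge\nabla_z\Psi)_{n,n}.$$
Fix $z_0\in\Omega$, and let $h_1,\dots,h_q$ generate $\mathcal K$ near $z_0$. By Theorem 3.1(2) and Lemma 2.5, for $z$ near $z_0$ we can write
$$\nabla_z\Psi(w,z)=\sum_ih_i(z)\,\Xi_i(w,z).$$
The forms $\Xi_i$ are smooth in $w$ and holomorphic in $z$. They are $O(\delta(a_j)^{-m})$ on $\operatorname{supp}\chi_j$, and for these $z$ we have $R_j\approx\delta(a_j)^{-1}$, with constants depending on $z_0$.

The integrals $\int(\beta\wedge g\wedge\Xi_i)_{n,n}$ are smooth in $z$. Near the pole this follows by substituting $w+z$ for $w$, and elsewhere by dominated convergence. So if $\chi_{j_0}(z_0)\ne0$, the holomorphic germ $F-F_{j_0}$ is a combination of the $h_i$ with smooth coefficients. Take Taylor series and discard the terms containing $\bar z-\bar z_0$. Then $F-F_{j_0}\in\mathcal K_{z_0}\mathbb C[[z-z_0]]$. By faithful flatness, $F-F_{j_0}\in\mathcal K_{z_0}$.

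**Step 3. $E\phi$ is bounded.** Fix $z\in\Omega$, and take $\pi_k,\epsilon_k$ from Lemma 4.2. For $N$ large, Lemma 2.3 gives
$$\sum_j\epsilon_{k(j)}R_j^{\mu-N}\lesssim\sum_k\epsilon_k\lesssim1.\tag{4.7}$$
Put $\varpi(w)=\sum_j\chi_j(w)\pi_{k(j)}$. By Lemma 4.2(1),
$$|\varpi-\pi_{k(j)}|+|\bar\partial\varpi|\lesssim\epsilon_{k(j)}\quad\text{on }\operatorname{supp}\chi_j.\tag{4.8}$$
Lemma 4.2(3), (4.8) and (4.7) show that
$$E\phi(z)=\int\omega_{n,n}+O(1),\qquad\omega=g\wedge\varpi\Psi(\cdot,z).$$
We have
$$\nabla_z\omega=g\wedge\varpi\nabla_z\Psi-g\wedge\bar\partial\varpi\wedge\Psi .$$
Let $w\in\operatorname{supp}\chi_j$. By Theorem 3.1(2),(3), each coefficient of $\nabla_z\Psi(w,z)$ is the value $\kappa(z)$ of a section $\kappa\in\mathcal K^\infty$ with $[\kappa]_j\lesssim1$. Lemma 4.2(2) and (4.8) therefore give
$$|\nabla_z\omega|\lesssim\epsilon_{k(j)}R_j^{\mu-N}\quad\text{on }\operatorname{supp}\chi_j .$$
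Now apply Lemma 2.4 with the norm $|\cdot|_z$. By (4.7),
$$\Big|\int\omega_{n,n}\Big|\lesssim\Big|\sum_j\chi_j(z)F_j(z)\Big|+\sum_j\epsilon_{k(j)}R_j^{\mu-N}\lesssim1 .$$
The constants do not depend on $z$. This finishes the convex case.

**Step 4. Strictly pseudoconvex domains.** Let $W$ be a Stein neighborhood of $\overline\Omega$ on which $\mathcal K$ is defined. By Fornæss [Fo, Theorem 9], we may regard $W$ as a closed submanifold of some $\mathbb C^{n'}$, with $\Omega=W\cap\Omega'$. Here $\Omega'$ is a smoothly bounded strongly convex domain whose boundary is transversal to $W$.

Let $\mathcal K'$ consist of the germs on $\mathbb C^{n'}$ whose restriction to $W$ lies in $\mathcal K$. Then $\phi$ is a section of $\mathcal O^r/\mathcal K'$ over $\Omega'$. It suffices to find uniformly bounded representatives on the ellipsoids $D(a,s_0)$ of $\Omega'$, for some $s_0$. We can then apply the convex case and restrict to $\Omega$.

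For $b\in\Omega$ near the boundary, the norms of $\Omega'$ satisfy
$$\|u\|_b\approx\frac{|\partial p(b)u|}{\delta(b)}+\frac{|u|}{\sqrt{\delta(b)}}.$$
By transversality, $T_bW$ has a complement inside $\ker\partial p(b)$ that makes a uniformly positive angle with it. Projection along this complement is a holomorphic retraction $q_b$ of a Euclidean ball of fixed radius about $b$ into $W$. It satisfies $\|q_b(x)-b\|_b\lesssim\|x-b\|_b$. For $b$ in a compact subset of $\Omega$, the orthogonal complement of $T_bW$ gives the same estimate.

Thus $q_b$ maps $D(b,s)$ into $\Omega$, for an $s$ independent of $b$. Holomorphic maps decrease the Kobayashi distance, so $q_b(D(b,C_0s_0))\subset B_\Omega(b,\varrho)$ when $s_0$ is small.

If $D(a,s_0)$ contains a point $b\in\Omega$, it lies in $D(b,C_0s_0)$, and we compose a representative on $B_\Omega(b,\varrho)$ with $q_b$. Otherwise $0$ is a representative. ∎

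**Remark 4.3.** In the convex case, smoothness and finite type were used only through Lemma 2.1(4). The theorem holds on every bounded convex domain satisfying that inequality.

## 5 Division and the Corona Problem

**Theorem 5.1.** *Let $A$ be a $q\times r$ matrix whose entries are holomorphic on $\Omega$ and meromorphic near $\overline\Omega$, and let $\varrho>0$. For $\phi\in\mathcal O(\Omega)^q$, the following are equivalent:*

1. *$AG=\phi$ for some $G\in H^\infty(\Omega)^r$.*
2. *There is $c$ such that on every ball $B_\Omega(a,\varrho)$ the equation has a holomorphic solution bounded by $c$.*

*The solution in (1) can be chosen linear in $\phi$, with $\|G\|_\infty\le C(\Omega,A,\varrho)\,c$.*

*Proof.* Only (2)⇒(1) needs proof. Clearing denominators locally shows that $\mathcal K=\ker A$ is coherent near $\overline\Omega$. Two local solutions differ by a section of $\mathcal K$. So the local solutions define a section of $\mathcal O^r/\mathcal K$, which is linear in $\phi$ and has norm at most $c$. Apply Theorem 4.1. ∎

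**Corollary 5.2.** *Suppose in addition that $A$ is bounded on $\Omega$, and that $AA^*\ge\epsilon^2I$ there for some $\epsilon>0$. Then $AG=I$ for a bounded holomorphic matrix $G$.*

*Proof.* The matrix $G_a=A(a)^*(A(a)A(a)^*)^{-1}$ has norm at most $1/\epsilon$. By the Schwarz lemma, $\|A(z)-A(a)\|\le\epsilon/2$ on $B_\Omega(a,\varrho)$ for a small $\varrho$ independent of $a$. On that ball, $G_a(A(z)G_a)^{-1}$ is a right inverse of norm at most $2/\epsilon$. Apply Theorem 5.1 to each column. ∎

The data need not be continuous on $\overline\Omega$. For example, $z_2^2/(1-z_1)$ is bounded on $\mathbb B_2$ and has no limit at $(1,0)$.

For the remaining applications we record two familiar facts. For an ellipsoid $\mathcal E$, write $s\mathcal E$ for its concentric dilate and $|\mathcal E|$ for its volume.

**Lemma 5.3.** *There are ellipsoids $\mathcal E_a\subset\Omega$, centered at $a\in\Omega$, such that:*

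1. *For each $s>0$ there is $\varrho>0$ with $B_\Omega(a,\varrho)\subset s\mathcal E_a$ for all $a$.*
2. *There are $h_a\in L^2_a(\Omega)$ with $\|h_a\|=1$ and $|h_a(a)|\gtrsim|\mathcal E_a|^{-1/2}$.*

*Proof.* In the convex case take $\mathcal E_a=D(a,1/\sqrt n)$. The Schwarz lemma for the maps $\ell_i(z-a)$ into a half-plane gives (1). For (2), normalize $\prod_i(2-\ell_i(z-a))^{-2}$. Its squared norm is $\lesssim|\det\Lambda_a|^2$, as one sees by integrating over the product of the half-planes.

In the strictly pseudoconvex case, let $\delta$ be the distance from $a$ to the boundary. Take complex normal radius $c\delta$ and tangential radii $c\sqrt\delta$. Then (1) follows from Graham's estimate of the Kobayashi metric [G], and (2) from Hörmander's estimate of the Bergman kernel on the diagonal [Hö, Theorem 3.5.1]. ∎

**Corollary 5.4.** *Let $f=(f_1,\dots,f_r)\in\mathcal O(\overline\Omega)^r$ and $d=\min(n,r)$. If $\phi\in\mathcal O(\Omega)$ and $|\phi|\le|f|^d$, then $\phi=\sum f_iG_i$ with $G_i\in H^\infty(\Omega)$.*

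*Proof.* Assume $f\not\equiv0$. As in [BrS], each point of $\overline\Omega$ has a neighborhood on which $|f|\lesssim|f'|$, for a $d$-tuple $f'$ of linear combinations of the $f_i$. Cover $\overline\Omega$ by finitely many small balls of this kind. For small $s$, each $V=s\mathcal E_a$ lies in one of them. Put $\sigma=\sup_V|f'|$.

We use Brudnyi's Remez inequality [Br]. For a nonzero function $h$ holomorphic near a closed ball, there are $C,c>0$ such that every convex body $V$ in the ball satisfies
$$|\{z\in V:|h(z)|\le\epsilon\sup\nolimits_V|h|\}|\le C\epsilon^c|V|.$$
So, for some $\theta>0$, the mean of $(|f'|/\sigma)^{-\theta}$ over $V$ is bounded independently of $a$.

Let $q=d-1$, and choose $\alpha>1$ with $2(\alpha-1)q\le\theta$. Skoda's theorem [Sk] gives holomorphic $G'$ on $V$ with $\sum f_i'G_i'=\phi$ and
$$\int_V|G'|^2|f'|^{-2\alpha q}\le\frac\alpha{\alpha-1}\int_V|\phi|^2|f'|^{-2\alpha q-2}\lesssim\sigma^{-2(\alpha-1)q}|V|.$$
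The mean of $|G'|^2$ over $V$ is therefore $\lesssim\sigma^{2q}\lesssim1$. So $G'$ is uniformly bounded on $\frac12V$. Apply Lemma 5.3(1) and Theorem 5.1. ∎

**Remark 5.5.** No smaller exponent works. If $0\in\Omega$, take $f=(z_1^k,\dots,z_d^k)$ and $\phi=(z_1\cdots z_d)^{k-1}$. Then $|\phi|\le|f|^{d(k-1)/k}$, but $\phi$ is not in the ideal. The corollary also shows that $|\phi|\le|f|$ implies $\phi^d\in\sum f_iH^\infty$. This is an analogue of Wolff's theorem in the disc; see [T] for that theorem and its sharpness for arbitrary bounded generators.

## 6 Commutant Lifting

Let $P$ and $Q$ be the modules attached to a coherent sheaf $\mathcal K$ near $\overline\Omega$.

**Theorem 6.1.** *Let $P'$ be any closed submodule of $L^2_a(\Omega)^q$, let $Q'=(P')^\perp$, and let $X:Q'\to Q$ be a bounded module map. There is a bounded holomorphic $r\times q$ matrix $\Theta$ such that*
$$\Theta P'\subset P,\qquad X=QM_\Theta|_{Q'},\qquad\|\Theta\|_\infty\le C\|X\|.$$
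*The constant depends only on $\Omega$, $\mathcal K$ and $q$. In particular, the commutant of $\{S_h\}$ consists of the compressions of the bounded holomorphic matrices that preserve $P$.*

*Proof.* Put $Y=XQ'$ and $F_i=Y(e_i)$, where $e_1,\dots,e_q$ are the constant basis vectors. For $h\in\mathcal O(\overline\Omega)$,
$$Y(he_i)-hF_i\in\mathcal K(\Omega).\tag{6.1}$$
The algebra $\mathcal O(\overline\Omega)$ is dense in $L^2_a(\Omega)$, by dilation in the convex case and by [K] in the strictly pseudoconvex case. So (6.1) holds for all $h\in L^2_a(\Omega)$.

Take $h=h_a$ from Lemma 5.3. On $\frac12\mathcal E_a$, the mean value inequality gives
$$|h_a|\lesssim|\mathcal E_a|^{-1/2},\qquad|Y(h_ae_i)|\lesssim\|X\|\,|\mathcal E_a|^{-1/2}.$$
By Cauchy's estimates, $|h_a|\gtrsim|\mathcal E_a|^{-1/2}$ on $s\mathcal E_a$, for a fixed small $s$. On that ellipsoid, $Y(h_ae_i)/h_a$ represents the class $\phi_i$ of $F_i$ and is bounded by $C\|X\|$. Thus $\|\phi_i\|_\varrho\lesssim\|X\|$ for a fixed $\varrho$.

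Let $\Theta$ have the columns $E\phi_i$. By (6.1), $Y-M_\Theta$ takes values in $P$. Hence $Y=QM_\Theta$. Since $Y$ vanishes on $P'$, we have $\Theta P'\subset P$. ∎

Douglas's lemma [D] says that an inclusion of operator ranges gives a factorization. For our multipliers, the factor can be chosen to be a multiplier.

**Corollary 6.2.** *Let $A$ and $\Phi$ be bounded holomorphic matrices on $\Omega$ with the same number of rows, and let $A$ be meromorphic near $\overline\Omega$. Then $\operatorname{ran}M_\Phi\subset\operatorname{ran}M_A$ on the Bergman space if and only if $\Phi=A\Theta$ for a bounded holomorphic matrix $\Theta$.*

*Proof.* Assume the inclusion, and take $\mathcal K=\ker A$, so that $P=\ker M_A$. By [D], $M_\Phi=M_AX$ for a bounded operator $X$ with values in $Q$. Since $M_A$ is injective on $Q$ and $M_AS_h=M_hM_A$ there, $X$ is a module map. Apply Theorem 6.1 with $P'=0$. The converse is clear. ∎

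**Example 6.3.** It is essential that $\mathcal K$ continues across the boundary. By [Se], there is an interpolating sequence for the Bergman space of the disc that is not a Blaschke sequence. The corresponding quotient module is similar to a diagonal one, so its commutant contains the idempotent that equals one at a single point of the sequence and zero at the others. No bounded holomorphic function takes these values. Both Theorem 4.1 and Theorem 6.1 fail for the ideal of this sequence.

## 7 Summary

For coherent data on $\overline\Omega$, bounded solvability is a local question in the Kobayashi metric. The proof has two independent parts. Flattening gives Hefer forms of uniform polynomial growth at every scale. The Schwarz lemma shows that, as one approaches a point, the number of nearly constant sections of $\mathcal K$ can only increase. It therefore changes at most $r$ times, and this allows the kernel to be corrected.

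For the quotient modules of [DW], and for their singular, non-reduced and higher rank versions, the result identifies all bounded module maps with multipliers.

The constants come from compactness and depend on $\mathcal K$. We give no effective bound for them, and we make no claim about the corona problem for arbitrary bounded data. It would be interesting to estimate them in terms of the degree when the data are rational.
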